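# Routing with More than One Vehicle

Claude

*Autonomous unpublished manuscript*

## Abstract

When several vehicles share a routing job, each brings a length budget of its own. The classical treatment, due to Frederickson, Hecht and Kim (1976), computes one tour and splits it. With $m$ vehicles, this turns an $\alpha$-approximation for one vehicle into an $(\alpha+1-1/m)$-approximation for minimizing the longest route.

We show that for every fixed $m$ the ratio $\alpha+\varepsilon$ is achievable, even if the vehicles have different endpoints and different budgets. Hence the min-max $m$-salesmen problem has exactly the approximation threshold of TSP, and its ratio drops from about $5/2-1/m$ to below $3/2$. The min-max $m$-postmen problem gets a polynomial-time approximation scheme (PTAS) in place of the ratio $2-1/m$. The proof has two parts:

1. We approximate the Lagrangian problem, which asks for a minimum weighted sum of route lengths, within $\alpha+\varepsilon$. This also gives ratios below $3/2$ for ordered TSP and multi-path TSP with a fixed number of terminals.

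2. We restore the budgets in steps resembling those of Grandoni and Zenklusen: guess the large part of a solution, take a fractional solution on a low-dimensional face, and patch it in a constant number of places.

## 1 Introduction

A fleet has finished its work when its last vehicle is back. A short total distance is therefore not enough, and the routes must be bounded one by one.

Formally, we are given an undirected graph $G=(V,E)$, not necessarily connected, with lengths $\ell:E\to\mathbb{Q}_{\ge 0}$ and a set $E_0\subseteq E$ of *required* edges. A family of walks *covers* $G$ if it visits every vertex and traverses every required edge. A *tour* is a single closed walk that covers $G$. There are $m=O(1)$ vehicles, and vehicle $j$ has endpoints $s_j,t_j$ and a budget $L_j\ge0$. The $m$-BUDGETED ROUTING problem is:

$$\text{find } s_j\text{–}t_j \text{ walks } P_j \text{ that cover } G, \text{ with } \ell(P_j)\le L_j,\ 1\le j\le m. \tag{1}$$

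Several well-studied problems belong to this setting:

- MIN-MAX $m$-TSP: $E_0=\emptyset$, all walks start and end at one depot, and $\max_j\ell(P_j)$ is minimized.
- MIN-MAX $m$-CHINESE POSTMAN: the same with $E_0=E$.
- $m$-PATH TSP: $E_0=\emptyset$, the endpoints are arbitrary, and $\sum_j\ell(P_j)$ is minimized.
- $m$-ORDERED TSP: the case $t_j=s_{j+1}$ (cyclically) of the previous problem. It asks for a shortest tour visiting $m$ given vertices in a given order.

The usual versions on a metric, where customers are visited once, follow by shortcutting.

Frederickson, Hecht and Kim [10] gave the ratio $\alpha+1-1/m$ for the first problem, where $\alpha$ is the ratio for TSP. They gave $2-1/m$ for the second, which is NP-hard for $m\ge2$. We know of no better published guarantee in general graphs, even for $m=2$. For the last two problems, the best ratios we know are $1.8833$ and $1.791$ [1], which hold for arbitrary $m$. We ask whether a fixed number of vehicles is harder to handle than a single one, and we show that it is not.

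### 1.1 Our Results

The following easy observation, proved in the appendix, shows what one can hope for.

**Theorem 1.** *For any fixed $m$, a polynomial-time $\alpha$-approximation for MIN-MAX $m$-TSP yields one for TSP.*

Our main result is a converse. An *$\alpha$-oracle* is a procedure that, given a connected induced subgraph of $G$ with its lengths and required edges, returns a tour of it at most $\alpha$ times as long as a shortest one. Here $\alpha\ge1$ is a constant, and oracle calls count as single operations.

**Theorem 2.** *Fix $m$ and $\varepsilon>0$. Given an $\alpha$-oracle, a deterministic polynomial-time algorithm either correctly reports that (1) is infeasible, or returns $s_j$–$t_j$ walks $P_j$ that cover $G$ and satisfy $\ell(P_j)\le(\alpha+\varepsilon)L_j$ for every $j$.*

To minimize the longest route, first compute a cover whose total length $\Lambda$ is within a factor 3 of the minimum (Lemma 6). The optimum lies in $[\Lambda/(3m),\Lambda]$. Trying the common budgets $(1+\varepsilon)^i\Lambda/(3m)$ therefore gives the ratio $(1+\varepsilon)(\alpha+\varepsilon)$.

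Deterministic polynomial-time oracles exist with the following ratios:

- some $\alpha<3/2-10^{-36}$ for TSP [14];
- $\alpha=7/5$ for TSP with unit lengths [19];
- any fixed $\alpha>1$ for TSP in planar graphs [4];
- $\alpha=1$ when $E_0=E$ [8].

Each of these classes is closed under induced subgraphs.

**Corollary 3.** *For every fixed $m$, MIN-MAX $m$-TSP has the same infimum of polynomial-time approximation ratios as TSP. It has a $(3/2-10^{-36})$-approximation, a $(7/5+\varepsilon)$-approximation for unit lengths, and a PTAS in planar graphs. MIN-MAX $m$-CHINESE POSTMAN has a PTAS. All these algorithms allow different depots for different vehicles.*

Our treatment of the budgets resembles the work of Grandoni and Zenklusen [13] on budgeted matchings and matroids. They observe that $m$ budgets push a basic solution only onto a face of dimension $m$. Such a point can be made integral by changing a constant number of elements, and a preliminary guess makes those elements negligible.

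Two obstacles arise for routing. The first is that we need an algorithm for the problem in which the budgets are moved into the objective. We give it in Section 3.

**Theorem 4. (Lagrangian problem)** *Fix $m$, $q$ and $\varepsilon>0$. Given an $\alpha$-oracle and weights $\lambda\in\{1,\dots,q\}^m$, one can find in polynomial time a cover by $s_j$–$t_j$ walks $P_j$, if one exists, that minimizes $\sum_j\lambda_j\ell(P_j)$ up to a factor $\alpha+\varepsilon$.*

**Corollary 5.** *For every fixed $m$, $m$-PATH TSP and $m$-ORDERED TSP have $(3/2-10^{-36})$-approximations.*

Theorem 4 rests on a dichotomy for a solution made of about $N$ walks. Either the graph breaks into small balls that are cheap to treat as single-vehicle instances, or a dynamic program can identify an $\Omega(1/\log N)$ fraction of the solution exactly. In the second case we recurse, and $N$ grows to $O(N\log N)$. The progress at depth $k$ is thus only $\Omega(1/(k\log k))$. This series diverges, so a constant depth suffices.

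The second obstacle is that covers are not closed under taking subsets. A route that is cut must be reconnected, and one reconnection may cost as much as a whole budget. In Section 4 we guess a partition of $V$ into *light* parts, which carry little length, and *hubs*, where reconnecting is almost free. In light parts we mix Lagrangian solutions, and in hubs we cut a tour into pieces. The face argument of [13] then rounds all these choices at once.

### 1.2 Related Work

Apart from tour splitting [10], which our treatment of hubs also uses, the main tool for min-max routing is covering by trees. It gives constant factors for any number of vehicles [2, 9], also with different speeds [12]. Approximation schemes are known in special metrics, such as trees [5] and, for fixed $m$, Euclidean instances [18]. For ordered and multi-path TSP, LP rounding gives $3/2+1/e$ [3, 7] and $1+2e^{-1/2}$ [7], which Alimi and Ruderer [1] recently improved to the values above.

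The closest work to Theorem 4 is that of Traub, Vygen and Zenklusen [20], who build on Blum et al. [6]. They reduce Path TSP to TSP with a loss of $\varepsilon$, which is the case $m=1$, $E_0=\emptyset$ of our theorems. Their reduction also handles the total length of closed routes from a fixed number of depots, studied before in [21]. See [17] for a prize-collecting counterpart.

From [20] we take the scheme of guessing the edges in small cuts by dynamic programming, recursing, and calling a TSP algorithm when guessing stalls. Their subproblems prescribe parities and connectivity. This cannot express that three vehicles must each travel from $s$ to $t$, nor which vehicle pays for an edge. Their progress comes from $T$-join duality. We replace it by *region growing* [11, 15], whose logarithmic loss is the reason for the divergence argument.

From [13] we use the theorem on faces of matroid polytopes. We need that theorem only for partition matroids, where it is akin to the Shapley–Folkman lemma and to the rounding in [16]. Hubs make cuts so cheap that the topological lemma of [13], which keeps the number of cuts small, is not needed.

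## 2 A Gluing Mechanism

Throughout, $n=|V|$ and $0<\varepsilon\le1$. We assume $\alpha\le2$, since doubling a shortest connected spanning subgraph that contains the required edges gives a 2-oracle.

Let $d_U$ be the distance in $G[U]$, and let $B_U(v,r)=\{u\in U: d_U(v,u)\le r\}$. This ball is empty for $r<0$ and equals $U$ for $r=\infty$. A set $W$ has *radius at most $R$* if $W=B_W(v,R)$ for some $v\in W$. A ball $B_U(v,r)$ with $0\le r<\infty$ has radius at most $r$.

A *task* $(U,\Pi)$ consists of a set $U\subseteq V$ and a multiset $\Pi$ of *requests* $(a,b,j)$, where $a,b\in U$ and $j$ is a vehicle. A *solution* provides an $a$–$b$ walk in $G[U]$ for every request, so that these walks cover $G[U]$. A walk may consist of one vertex. The *load* of vehicle $j$ is the total length of the walks for its requests.

**Lemma 6.** *In polynomial time one can decide whether a task has a solution and, if so, find one whose total length is at most three times the minimum.*

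*Proof.* Compute a shortest $a$–$b$ path in $G[U]$ for every request. Also compute a shortest edge set $F$ in $G[U]$ that contains the required edges and connects every vertex to the start of some request. This is a minimum spanning tree problem after contracting the required edges and identifying the starts.

If a solution of length $\Lambda$ exists, then the paths exist and have total length at most $\Lambda$, and the same holds for $F$. Double each component of $(U,F)$ and prepend it, as a closed walk, to a path that starts in it. $\square$

Let $U$ be partitioned into parts. A *skeleton* for $(U,\Pi)$ gives every request $(a,b,j)$ a sequence

$$(a_0,b_0),\,e_1,\,(a_1,b_1),\,\dots,\,e_z,\,(a_z,b_z),\qquad a_0=a,\quad b_z=b.$$

Here $a_i$ and $b_i$ lie in a common part, and $e_i$ is an edge $b_{i-1}a_i$ between different parts. Every required edge between different parts must occur. The *size* of the skeleton is the number of edge occurrences.

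The requests $(a_i,b_i,j)$ define one task on each part. Arbitrary solutions of these tasks can be *glued* along the edges $e_i$ into a solution of $(U,\Pi)$. If $|\Pi|$ and the size are bounded by constants, a partition has polynomially many skeletons.

In the analysis we fix a cover $\mathcal Q=(Q_1,\dots,Q_m)$ of $G$ by $s_j$–$t_j$ walks. A *step* is one traversal of an edge by one of these walks. For nonempty $W\subseteq V$, the maximal subwalks of $\mathcal Q$ inside $W$ solve a task $(W,\Pi_W)$, given by their endpoints and vehicles. We write $p(W)=|\Pi_W|\ge1$ for their number, $\mu_j(W)$ for the load of vehicle $j$, and $\mu(W)=\sum_j\mu_j(W)$. For any partition of $U$, the steps between different parts form a skeleton for $(U,\Pi_U)$, whose tasks are the $(W,\Pi_W)$.

Let $W\subseteq U$. A maximal subwalk in $W$ begins either where one in $U$ begins, or after a step from $U\setminus W$ into $W$. Hence

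$$p(W)\le p(U)+\#\{\text{steps between } W \text{ and } U\setminus W\}, \tag{2}$$

and for a partition $\mathcal W$ of $U$,

$$\sum_{W\in\mathcal W}p(W)=p(U)+\#\{\text{steps between different parts}\}. \tag{3}$$

Let $\nu_{U,v}(r)$ be the number of steps between $B_U(v,r)$ and $U\setminus B_U(v,r)$. A step along an edge $e$ of $G[U]$ is counted for an interval of radii of length at most $\ell(e)$, so

$$\int_0^\infty\nu_{U,v}(r)\,dr\le\mu(U). \tag{4}$$

Finally, suppose that $W$ has radius at most $R$. Joining both ends of each subwalk to the center gives a tour of $G[W]$ of length at most $\mu(W)+2Rp(W)$. The oracle's tour $C_W$ therefore satisfies

$$\ell(C_W)\le\alpha\mu(W)+4Rp(W). \tag{5}$$

## 3 An Algorithm for the Lagrangian Problem

This section proves Theorem 4. The *cost* of a solution is the sum of its loads weighted by $\lambda$, and $\mathcal Q$ is a cover of minimum cost. Section 3.1 gives the algorithm, Section 3.2 the dichotomy, and Section 3.3 the analysis.

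### 3.1 The Dynamic Program

A *ring* of $U$ is a nonempty set $B_U(v,r')\setminus B_U(v,r)$ with $v\in U$. A set has $O(n^3)$ rings. They include the set itself, its nonempty balls, and the nonempty complements of its balls. Let $\mathcal U_0=\{V\}$, and let $\mathcal U_{h+1}\supseteq\mathcal U_h$ consist of all rings of members of $\mathcal U_h$.

For constants $H$ and $P$ chosen below, a *state* is a task $(U,\Pi)$ with $U\in\mathcal U_H$ and $|\Pi|\le P$. We process the states in order of increasing $|U|$. For each solvable state we store the cheapest of the following solutions.

- **(a)** The solution of Lemma 6.
- **(b)** If $G[U]$ is connected: a shortest path for each request, with the oracle's tour $C_U$ prepended to the path of a request of smallest weight.
- **(c)** For each partition of $U$ into two members of $\mathcal U_H$, and each skeleton whose two tasks are solvable states: the result of gluing the two stored solutions.

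We return the solution stored for the input task. There are polynomially many states, and the skeletons in (c) have size at most $2P$. So the running time is polynomial.

Whenever $(W,\Pi_W)$ is a state, define its *excess*

$$\Delta(W)=(\text{cost of the stored solution})-\alpha\sum_j\lambda_j\mu_j(W).$$

**Lemma 7.** *Whenever the excesses involved are defined:*

*(a) $\Delta(W)\le3q\,\mu(W)$;*

*(b) $\Delta(W)\le6qR\,p(W)$ if $W$ has radius at most $R$;*

*(c) $\Delta(W)\le\Delta(W')+\Delta(W'')$ if $W$ is the disjoint union of $W'$ and $W''$.*

*Proof.* Each bound comes from the candidate with the same letter. Part (a) follows from Lemma 6.

In (b), the tour is charged the smallest weight present in $\Pi_W$. By (5) it costs at most $\alpha\sum_j\lambda_j\mu_j(W)+4qRp(W)$. The paths cost at most $2qRp(W)$.

In (c), use the skeleton given by $\mathcal Q$. Its edges cost the same in the glued solution as in $\mathcal Q$, and $\alpha\ge1$. $\square$

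### 3.2 A Property of Growing Balls

In the next lemma, a small value of $g$ makes Lemma 7(b) effective. A large value means that much of $\mathcal Q$ runs between the sets of $\mathcal R$, where gluing reproduces it exactly.

**Lemma 8.** *Let $\mu(U)>0$, let $N\ge p(U)$, and put $R=\mu(U)/N$ and $y=\ln(4N)$. There are partitions $\mathcal B$ and $\mathcal R$ of $U$ and a number $g\ge0$ with the following properties.*

*(i) Every $B\in\mathcal B$ has radius at most $R$, and $R\sum_{B\in\mathcal B}p(B)\le Rp(U)+4yg$.*

*(ii) $\sum_{A\in\mathcal R}\mu(A)\le\mu(U)-g$.*

*(iii) Each of the two partitions can be reached from $U$ by repeatedly splitting a set in two. Every set $W$ that occurs has $p(W)\le13Ny$ and arises from $U$ by taking a ring at most $13Ny$ times.*

*Proof.* Put $U_1=U$. While $U_i\neq\emptyset$, pick $v_i\in U_i$, and write $S_i(r)=B_{U_i}(v_i,r)$ and $\nu_i=\nu_{U_i,v_i}$. Call a radius $r\ge0$ *narrow* if $\nu_i(r)\le4N$. By (4), the other radii have measure at most $\mu(U)/(4N)=R/4$. Define

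$$g_i(r)=\int_0^r\nu_i(x)\,\mathbf 1[x\text{ is narrow}]\,dx .$$

We claim that some narrow $r_i\le R$ satisfies

$$R\,\nu_i(r_i)\le4y\,g_i(r_i). \tag{6}$$

This is clear if $\nu_i$ vanishes somewhere on $[0,R]$. Otherwise $\nu_i\ge1$ on $[0,R]$, so $g_i(R/2)\ge R/4$. Also $g_i(R)\le NR$ by (4). Thus

$$\int_{R/2}^{R}\frac{\nu_i(r)}{g_i(r)}\,\mathbf 1[r\text{ is narrow}]\,dr=\ln\frac{g_i(R)}{g_i(R/2)}\le y .$$

The narrow radii in $[R/2,R]$ have measure at least $R/4$, so one of them satisfies (6).

Set $B_i=S_i(r_i)$ and $U_{i+1}=U_i\setminus B_i$. The sets $B_i$ form $\mathcal B$. The distinct sets $S_i(r)$ with narrow $r\le r_i$ form a chain that ends in $B_i$. Its smallest member and its successive differences partition $B_i$. These sets, over all $i$, form $\mathcal R$. Put $g=\sum_ig_i(r_i)$.

*(i)* The number of steps between different members of $\mathcal B$ is $X=\sum_i\nu_i(r_i)$. By (6), $RX\le4yg$. Now apply (3).

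*(ii)* A step contributes to $g_i(r_i)$ only if both its ends lie in $U_i$ and at least one lies in $B_i$. This holds for at most one $i$, and the contribution is at most the length of the step. If the contribution is positive, some $S_i(r)$ with narrow $r\le r_i$ separates the two ends. They then lie in different members of $\mathcal R$. Hence the steps between different members of $\mathcal R$ have total length at least $g$.

*(iii)* By (ii), $g\le\mu(U)=NR$, so $X\le4Ny$. To reach $\mathcal B$, split $U_i$ into $B_i$ and $U_{i+1}$ as long as $U_{i+1}\ne\emptyset$. To go on to $\mathcal R$, peel the differences of the chain off each $B_i$, from the outside in.

A step between one of these sets and the rest of $U$ is either counted in $X$, or crosses one of at most two narrow cuts that bound the set. By (2) and $y\ge1$, every set $W$ that occurs has

$$p(W)\le N+X+8N\le13Ny.$$

Finally, $U_{i+1}$ and all occurring subsets of $B_i$ are rings of $U_i$. By (3), $|\mathcal B|\le p(U)+X\le13Ny$. $\square$

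### 3.3 The Analysis

Let $\eta=\varepsilon/(12q)$, and define

$$N_0=\lceil m/\eta\rceil,\qquad y_k=\ln(4N_k),\qquad N_{k+1}=\lceil13N_ky_k/\eta\rceil .$$

The short proof of the next lemma is in the appendix.

**Lemma 9.** $\sum_{k\ge0}1/y_k=\infty$.

*Proof of Theorem 4.* By Lemma 9 there is a constant $D=D(m,q,\varepsilon)$ with

$$3q\prod_{k<D}\Big(1-\frac{\eta}{4y_k}\Big)\le\varepsilon. \tag{7}$$

Let $h_k=N_1+\dots+N_k$, with $h_0=0$. Run the dynamic program with $H=h_D$ and $P=N_D$. Say that $U$ has *level $k$* if $U\in\mathcal U_{h_k}$ and $p(U)\le\eta N_k$. Then $V$ has level 0, and the excess is defined for every set of level at most $D$. Put

$$\beta_D=3q,\qquad\beta_k=\max\Big\{\varepsilon,\ \Big(1-\frac{\eta}{4y_k}\Big)\beta_{k+1}\Big\}\quad(k<D).$$

By (7), $\beta_0=\varepsilon$. We show by downward induction on $k$ that every $U$ of level $k$ satisfies $\Delta(U)\le\beta_k\mu(U)$.

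If $k=D$ or $\mu(U)=0$, this is Lemma 7(a). Otherwise apply Lemma 8 with $N=N_k$. By (iii), all sets that occur have level $k+1$. So Lemma 7(c) gives both

$$\Delta(U)\le\sum_{B\in\mathcal B}\Delta(B)\qquad\text{and}\qquad\Delta(U)\le\sum_{A\in\mathcal R}\Delta(A).$$

Suppose that $4y_kg\le\eta\mu(U)$. Since also $Rp(U)\le\eta\mu(U)$, Lemma 7(b) and (i) give

$$\Delta(U)\le6q\,\big(Rp(U)+4y_kg\big)\le12q\eta\,\mu(U)=\varepsilon\mu(U).$$

Suppose instead that $4y_kg>\eta\mu(U)$. Then the induction hypothesis and (ii) give

$$\Delta(U)\le\beta_{k+1}\big(\mu(U)-g\big)\le\Big(1-\frac{\eta}{4y_k}\Big)\beta_{k+1}\,\mu(U).$$

This completes the induction. In particular $\Delta(V)\le\varepsilon\mu(V)\le\varepsilon\sum_j\lambda_j\ell(Q_j)$, as required. $\square$

## 4 An Algorithm for $m$-BUDGETED ROUTING

Now let $\mathcal Q$ be a feasible solution of (1). We first aim for an additive error of $\varepsilon\sum_jL_j$. If $\sum_jL_j=0$, Lemma 6 solves the instance. So we choose units with $\sum_jL_j=1$, and then $\mu(V)\le1$. Set

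$$q=\lceil8/\varepsilon\rceil,\qquad\gamma=\frac{\varepsilon}{46mq}\le\frac14 .$$

To *guess* an object means to try all its polynomially many possibilities. A branch is abandoned if one of the constructions below fails or exceeds its stated size.

### 4.1 The Guessing Step

**Lemma 10.** *There are a number $\rho\le\gamma^2$ and a partition of $V$ into light parts and at most $1/\gamma$ hubs such that:*

*(i) every light part $W$ has $\mu(W)\le\gamma$;*

*(ii) every hub has radius at most $\rho$, and $\rho\sum_{W\text{ hub}}p(W)\le\gamma^2$;*

*(iii) the number of parts, and the number of steps between them, are bounded in terms of $m$ and $\gamma$.*

*The partition and its skeleton can be guessed in polynomial time.*

*Proof.* Write $B(v,r)=B_V(v,r)$ and $\nu_v=\nu_{V,v}$. Let $R=\gamma^3/(4m)$, and define $\delta>0$ by $\ln(R/(2\delta))=4/\gamma^4$.

Call $v$ *dense* if $\mu(B(v,\delta))>\gamma$. Let $Z$ be a maximal set of dense vertices whose $\delta$-balls are pairwise disjoint. Then $|Z|\le1/\gamma$, and every dense vertex is within distance $2\delta$ of $Z$.

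By (4), the function $\nu_Z=\sum_{v\in Z}\nu_v$ has integral at most $1/\gamma$. Since $\int_{2\delta}^Rdr/r=4/\gamma^4$, some $r\in[2\delta,R]$ satisfies $r\,\nu_Z(r)\le\gamma^3/4$.

Form the intersection graph of the balls $B(v,r)$, $v\in Z$. The hubs are the unions of its components. Each has radius at most $2r|Z|\le\rho:=2r/\gamma$, and $\rho\le\gamma^2$. A maximal subwalk in a hub begins at the start of some $Q_j$, or after a step that enters one of these balls. Therefore

$$\rho\sum_{W\text{ hub}}p(W)\le\frac2\gamma\,\big(rm+r\nu_Z(r)\big)\le\gamma^2 .$$

Let $Y$ be a maximal set of vertices outside the hubs with pairwise distances greater than $\delta/2$. The walk $Q_j$ visits at most $1+2\ell(Q_j)/\delta$ of them, so $|Y|\le m+2/\delta$. For each $v\in Y$, use (4) to choose $r_v\in[\delta/2,\delta]$ with $\nu_v(r_v)\le2/\delta$.

The balls $B(v,r_v)$ contain all vertices outside the hubs. Order these balls, and assign each such vertex to the first one that contains it. The nonempty classes are the light parts. All dense vertices lie in hubs, so no vertex of $Y$ is dense. This gives (i).

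A step between different parts crosses the boundary of a chosen ball. So there are at most $\nu_Z(r)+2|Y|/\delta\le(1+2|Y|)/\delta$ such steps, and (iii) follows. The partition is determined by a bounded list of balls, and $G$ has at most $n^2$ nonempty balls of finite radius. $\square$

From now on the algorithm knows the parts, the skeleton, and all the tasks $(W,\Pi_W)$.

### 4.2 The Patching Procedure

We break the work in the hubs into pieces that can be moved between vehicles. A vehicle is *eligible* for a piece in hub $W$ if it has a request in $\Pi_W$.

**Lemma 11.** *In polynomial time one can compute at most $4/\gamma$ walks, called pieces, each inside a hub, such that:*

*(i) given any assignment of the pieces to eligible vehicles, one can efficiently solve all hub tasks so that each vehicle's total load exceeds the length of its pieces by at most $17\gamma$;*

*(ii) some fractional assignment to eligible vehicles gives each vehicle $j$ length at most $\alpha\sum_{W\text{ hub}}\mu_j(W)+3\gamma$, and splits no piece longer than $2\gamma$.*

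*Proof.* Call an edge *long* if its length exceeds $\gamma$. Consider a hub $W$. Each long required edge of $G[W]$ becomes a *big* piece. Let $b_W$ be their number. As $\mathcal Q$ traverses all of them, $\sum_Wb_W\le1/\gamma$.

In the oracle's tour $C_W$, replace every traversal of a long edge by a shortest path in $G[W]$. This path has length at most $2\rho\le\gamma$. Cut the resulting walk into consecutive *small* pieces, ending a piece as soon as its length reaches $\gamma$. Small pieces have length at most $2\gamma$, and the big and small pieces together cover $G[W]$.

No replacement lengthens the tour, and the replacement of an edge $e$ saves at least $\ell(e)-2\rho$. Every big piece occurs in $C_W$. By (5), the pieces in $W$ therefore have total length at most

$$\alpha\mu(W)+\xi_W,\qquad\text{where }\xi_W=4\rho p(W)+2\rho b_W. \tag{8}$$

Lemma 10 gives $\sum_W\xi_W\le4\gamma^2+2\gamma\le3\gamma$. So all pieces together have length at most 3. Apart from at most one per hub, each has length at least $\gamma$. Hence there are at most $4/\gamma$ pieces.

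For (i), a vehicle serves a piece by a round trip from the start of one of its requests in that hub. This adds at most $4\rho$ to the length of the piece. Each request is then completed by a path of length at most $2\rho$. The total overhead is at most $16\rho/\gamma+2\gamma^2\le17\gamma$.

For (ii), give each big piece to a vehicle that traverses it in $\mathcal Q$. In hub $W$, vehicle $j$ thereby receives some length $a_j\le\mu_j(W)$. By (8), the small pieces of $W$ have total length at most $\sum_j(\alpha\mu_j(W)-a_j)+\xi_W$. The terms of the sum are nonnegative, and they vanish for ineligible vehicles. So the small pieces can be shared fractionally among the eligible vehicles, with $j$ receiving at most $\alpha\mu_j(W)-a_j+\xi_W$. Summing over the hubs proves (ii). $\square$

In light parts, Theorem 4 supplies the fractional solution.

**Lemma 12.** *For each light part $W$ one can compute, in polynomial time, at most $q^m$ solutions of $(W,\Pi_W)$ whose load vectors lie in $[0,3q\gamma]^m$. Some convex combination $\bar x$ of these vectors satisfies $\bar x_j\le\alpha\mu_j(W)+4\mu(W)/q$ for all $j$.*

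*Proof.* By Lemma 10(iii) and (2), $\Pi_W$ has a bounded number of requests. For each $\lambda\in\{1,\dots,q\}^m$, treat every request $(a,b,j)$ as a separate vehicle of weight $\lambda_j$, and apply Theorem 4 to $G[W]$ with accuracy $1/q$. The resulting load vector $x^\lambda$ satisfies

$$\sum_j\lambda_jx_j^\lambda\le\Big(\alpha+\frac1q\Big)\sum_j\lambda_j\mu_j(W)\le3q\gamma .$$

This bounds its entries.

Let $\pi\in\mathbb R^m$ be a probability vector, and choose $\lambda_j=\max\{1,\lceil q\pi_j\rceil\}$. Then $\pi_j\le\lambda_j/q\le\pi_j+1/q$, and so

$$\sum_j\pi_jx^\lambda_j\le\Big(\alpha+\frac1q\Big)\Big(\sum_j\pi_j\mu_j(W)+\frac{\mu(W)}q\Big)\le\alpha\sum_j\pi_j\mu_j(W)+\frac{4\mu(W)}q .$$

The minimax theorem, applied to the matrix with entries $x_j^\lambda-\alpha\mu_j(W)$, gives $\bar x$. $\square$

### 4.3 The Algorithm

Theorem 4 of Grandoni and Zenklusen [13] states that a point on a $d$-dimensional face of a matroid polytope has at most $2d$ fractional components, and that these sum to at most $d$. We use it in the following form.

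**Lemma 13.** *Let $M_1,\dots,M_h\subseteq[0,b]^m$ be finite sets, and let $\bar x^i\in\operatorname{conv}M_i$. There are $x^i\in M_i$ with $\sum_ix^i_j\le\sum_i\bar x^i_j+mb$ for all $j$.*

*Proof.* Consider the partition matroid on the disjoint union of the $M_i$ whose bases pick one vector from each set. Intersect its base polytope, in variables $z_x$, with the $m$ constraints $\sum_xz_x\,x\le\sum_i\bar x^i$. The intersection is nonempty, and any vertex $z$ of it lies on a face of the matroid polytope of dimension at most $m$.

So the fractional components of $z$ sum to at most $m$. Each set $M_i$ on which $z$ is not integral contributes exactly 1 to this sum, and hence there are at most $m$ such sets. Choose arbitrarily in these, and follow $z$ in the others. $\square$

Our algorithm guesses the partition and skeleton of Lemma 10. It computes the pieces of Lemma 11 and the solutions of Lemma 12. It then tries each of the constantly many ways to select one solution per light part and one eligible vehicle per piece, and glues the results. It returns the cover that minimizes $\max_j(\ell(P_j)-\alpha L_j)$.

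**Lemma 14.** *On a feasible instance, this algorithm runs in polynomial time and returns a cover with $\ell(P_j)\le\alpha L_j+\varepsilon\sum_iL_i$ for all $j$.*

*Proof.* The running time follows from Lemmas 10–12. Consider the correct guess, and let $\sigma_j$ be the length of the skeleton edges of vehicle $j$. Then $\ell(Q_j)=\sigma_j+\sum_W\mu_j(W)$, where the sum runs over all parts.

Assign the pieces longer than $2\gamma$ as in Lemma 11(ii). Each remaining piece, and each light part, offers a finite set of load vectors in $[0,3q\gamma]^m$. Lemmas 11(ii) and 12 provide a convex combination from each set. Round these by Lemma 13, and add the overhead of Lemma 11(i). This gives one of the covers that the algorithm tries, and it satisfies

$$\ell(P_j)\le\sigma_j+\alpha\sum_W\mu_j(W)+3\gamma+\frac4q+3mq\gamma+17\gamma\le\alpha L_j+\frac4q+23mq\gamma\le\alpha L_j+\varepsilon.\qquad\square$$

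For equal budgets this already proves Theorem 2. It remains to handle budgets of very different sizes.

*Proof of Theorem 2.* The output can be checked, and the algorithm reports infeasibility if no branch meets the claimed bounds. So we may assume that a feasible solution $\mathcal Q$ exists. We use induction on $m$. Order the budgets so that $L_1\ge\dots\ge L_m$, and let $\kappa=\varepsilon/(36m^2)$.

Suppose that $L_{i+1}\ge\kappa L_i$ for all $i<m$, which includes the case $m=1$. Then $L_j\ge(\kappa^m/m)\sum_iL_i$ for every $j$. Lemma 14 with accuracy $\varepsilon\kappa^m/m$ gives the claim.

Otherwise fix $i$ with $L:=L_{i+1}<\kappa L_i$. Call the vehicles $j\le i$ *large* and the others *small*. In $\mathcal Q$, a small vehicle $j$ stays inside $B_V(s_j,L)$. Group the small vehicles by the components of the intersection graph of these balls. A group is *touched* if a large vehicle visits one of its balls. Guess the touched groups, and let $V'$ be the union of the balls of the untouched groups.

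The vehicles of untouched groups stay in $V'$, and all other vehicles avoid $V'$. Thus no required edge leaves $V'$. If $V'\ne\emptyset$, the untouched vehicles form a feasible instance on $G[V']$ with fewer than $m$ vehicles, and we solve it by induction.

Now let $j$ belong to a touched group. Within the union of that group's balls, every vertex is at distance at most $2mL$ from $s_j$. So a large vehicle can make a detour to $s_j$, follow $Q_j$ forth and back, and return. This detour avoids $V'$ and has length at most $6mL$. All such detours together have length at most $6m^2L\le\varepsilon L_i/6$.

Hence the large vehicles alone, with budgets $(1+\varepsilon/6)L_j$, form a feasible instance on $G[V\setminus V']$. We solve it by induction with accuracy $\varepsilon/2$. This suffices, because $(\alpha+\varepsilon/2)(1+\varepsilon/6)\le\alpha+\varepsilon$. Each small vehicle $j$ of a touched group takes a shortest $s_j$–$t_j$ path, which has length at most $L_j$. $\square$

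## 5 Conclusions

For every fixed number of vehicles, min-max routing can be approximated as well as routing a single vehicle, up to any $\varepsilon>0$. The result concerns approximability only: the exponent of the running time is an iterated exponential in $m/\varepsilon$. It would be interesting to achieve the same ratio in time $f(m,\varepsilon)\,n^{O(1)}$. For MIN-MAX $m$-CHINESE POSTMAN one may also ask for a fully polynomial scheme.

Our proof says nothing when $m$ is part of the input, since both the guessing and the rounding depend on the number of budgets. It also uses symmetric lengths, which make it cheap to return to the center of a small ball. We do not know whether a comparable reduction exists for asymmetric lengths.

## Appendix

*Proof of Theorem 1.* Take a TSP instance with optimum $\tau$. Glue $m$ copies of it at one vertex, and make that vertex the depot. Sending one vehicle through each copy shows that the min-max optimum is at most $\tau$. An $\alpha$-approximate solution thus has total length at most $m\alpha\tau$.

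Cut its walks at every visit to the depot. Each resulting closed walk stays in one copy, and the walks in a copy concatenate to a tour of that copy. The shortest of these $m$ tours has length at most $\alpha\tau$. $\square$

*Proof of Lemma 9.* We have $N_{k+1}\le14N_ky_k/\eta$. With $C=\ln(14/\eta)\ge1$, this gives

$$y_{k+1}\le y_k+\ln y_k+C. \tag{9}$$

Since $\ln y\le\sqrt y$, it follows that $y_{k+1}\le(\sqrt{y_k}+C)^2$. Hence $y_k\le(\sqrt{y_0}+Ck)^2$. Substituting this into the logarithm in (9) gives $y_{k+1}-y_k=O(\log k)$, and so $y_k=O(k\log k)$. The hidden constants depend only on $m$ and $\eta$. The lemma follows because $\sum_{k\ge2}1/(k\log k)$ diverges. $\square$
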